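# Strong State Evolution: Universal Edges and Outliers for Random Matrices Built from Their Own Iterates

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider matrices formed from a random matrix and the iterates of a first-order algorithm run on that same matrix. Hessians along gradient descent and trained weights of neural networks are of this kind. State evolution describes the iterates and free probability describes the bulk spectrum, but neither controls extreme eigenvalues. We prove that the operator norm of every polynomial in the random matrices, in bounded diagonal matrices of iterates, and in outer products of iterates converges to the norm of an explicit operator on the Hilbert space of state evolution. This determines all edges, outliers and outlier eigenvectors. The result holds for Wigner and i.i.d. matrices with general entries, under a tail condition and a support condition that are both necessary. The main tool is a substitute for Gaussian conditioning that is accurate in operator norm. As applications, we prove a recent prediction for the outliers of trained weight matrices, the universality of Hessian spectra along gradient descent, and the existence of an infinite-width limit for the sharpness of deep ReLU networks trained in one pass.

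## 1 Introduction

We study the spectrum of a random matrix after an algorithm has used it. Let $W$ be an $n\times n$ matrix with independent entries of variance $1/n$. Let $x^1,\dots,x^k\in\mathbb R^n$ be computed by finitely many entrywise nonlinearities and multiplications by $W$ or $W^\top$. Approximate message passing (AMP), gradient descent for multi-index models, and the training of wide networks all have this form. Our object is
$$P=Q\big(W,\;W^\top,\;\operatorname{diag}(x^i),\;x^i(x^j)^\top/n\big),\tag{1}$$
where $Q$ is a noncommutative polynomial. Hessians, Jacobians, trained weights and the matrices behind spectral estimators are instances of (1).

Two aspects of this model are well understood. The empirical law of the iterates is given by *state evolution* [Bol14, BM11], also known as dynamical mean-field theory or the master theorem of tensor programs [Yan20]. The empirical spectral distribution of $P$ is the same as if $W$ were independent of the iterates [Yan20, GY22].

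Stability, local convexity and recovery depend instead on extreme eigenvalues, and for these the dependence matters. Already $W^\top\operatorname{diag}(f(Wx))W$ can have an outlier that is absent from its independent counterpart [LL20, MM19]. State evolution can exhibit an outlier by producing an approximate eigenvector. It cannot exclude eigenvalues that no finite iteration detects. This raises the following question.

> Does state evolution determine the entire limiting spectrum of (1), and is that spectrum independent of the law of the entries?

To our knowledge, existing answers concern particular polynomials and rely on Gaussianity or rotational invariance. These assumptions make the conditional law of $W$ given the iterates explicit, and that tool is unavailable even for Rademacher entries.

**Contributions.** We answer both parts of the question affirmatively.

1. We prove a conditioning theorem for general entries (Theorem 1). After a matrix–vector product is revealed, the matrix equals a fresh copy of itself plus an explicit low-rank term, up to an error of vanishing operator norm.
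2. We prove that $\|P\|$ converges to the norm of a universal operator for every polynomial (Theorem 3). Spectra, outlier multiplicities and outlier eigenvectors converge as well (Corollary 4).
3. We prove the outlier equation that [LPB26] predicts for trained weights, in the square case, and show that there are no further outliers (Corollary 5).
4. We obtain the limiting spectrum of the full Hessian along gradient descent for any fixed number of neurons and non-Gaussian data (Corollary 6). We also show that the sharpness of deep ReLU networks, measured empirically in [NMHO24], has an infinite-width limit under one-pass training (Corollary 7).

## 2 Related work

**State evolution.** Gaussian conditioning is due to [Bol14, BM11]. Universality of the iterates has been proved by moment and interpolation methods [BLM15, CL21, GY22], most recently under a fourth-moment tail condition [DK26]. These results concern empirical averages. The view of a random matrix as an operator on state evolution variables appears in [YL23] and, in a tree basis, in [JP24]. We use that formalism.

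**Strong convergence.** Norm convergence of polynomials is known for Gaussian matrices [HT05] and Wigner matrices [And13], also jointly with *independent* deterministic matrices [Mal12, BC17, FSW21, BvH24]. Our proof takes the independent case as an input. The work [CEA26] proves norm convergence for matrix-valued iterates, which is a different problem.

**Data-dependent spectra.** For Gaussian disorder, [Cel24] bounds the Hessian of the TAP free energy near AMP iterates. For Gaussian data, [MW26] locates Hessian outliers along gradient descent, for one neuron or for the diagonal blocks of a wide model. The works [MTV22, ZJVM26] identify the outlier of a spectral estimator by following a power iteration with state evolution and bounding the bulk separately. The last step of our proof uses this technique. From [ZJVM26] we also use a strong freeness lemma for real Ginibre matrices and a coupling for Haar matrices.

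## 3 Preliminaries

### 3.1 Notation and definitions

We write $\langle x,y\rangle_n=x^\top y/n$, $\|x\|_n^2=\langle x,x\rangle_n$ and $y\otimes x=yx^\top/n$. The same normalization is used for stacked vectors and for $n\times m$ arrays. For matrices and operators, $\|\cdot\|$ is the operator norm, and $\|\cdot\|_{\rm ess}$ is the distance to the compact operators.

Limits are in probability as $n\to\infty$, and "w.h.p." means with probability tending to one. We write $x\approx y$ if $\|x-y\|_n\to0$, and $A\approx B$ if $\|A-B\|\to0$. The notation $(x^1,\dots,x^k)\xrightarrow{W_2}(\mathsf X_1,\dots,\mathsf X_k)$ means that the empirical law of the rows converges in Wasserstein-2 distance.

### 3.2 Model

**(A1)** We are given finitely many independent $n\times n$ matrices. Each is of *i.i.d. type*, or of *Wigner type* (symmetric with zero diagonal). The entries of $\sqrt n\,W$, above the diagonal in the Wigner case, are i.i.d. copies of a variable $A$ with
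$$\mathbb EA=0,\qquad \mathbb EA^2=1,\qquad \lim_{t\to\infty}t^4\,\mathbb P(|A|>t)=0.$$
The law of $A$ may depend on the matrix but not on $n$.

**(A2)** The initial array $x^0\in\mathbb R^{n\times k_0}$ is independent of the matrices, and $x^0\xrightarrow{W_2}\mathsf X_0$.

We list the matrices and their transposes as $(W_\alpha)$, with $W_{\bar\alpha}=W_\alpha^\top$. Thus $\bar\alpha=\alpha$ exactly for Wigner type. Adding a diagonal of vanishing norm, as in the GOE, changes nothing below. Rectangular matrices are handled as blocks of square ones.

A *program* is a finite list of vectors that starts with the columns of $x^0$. Every later vector is either a Lipschitz function of earlier ones, applied entrywise, or $W_\alpha$ times an earlier one. The instructions do not depend on $n$.

### 3.3 The space of state evolution

Let $\mathcal H_{-1}=\{0\}$ and $\mathcal H_0=L^2(\sigma(\mathsf X_0))$. Given $\mathcal H_t$, choose an orthonormal basis $(e_{t,j})_j$ of $\mathcal H_t\ominus\mathcal H_{t-1}$. Introduce new independent standard Gaussians $\xi_{\alpha,t,j}$. Let $\mathcal H_{t+1}$ be the $L^2$ space generated by $\mathsf X_0$ and all Gaussians introduced so far.

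Let $\mathcal H$ be the closure of $\bigcup_t\mathcal H_t$, and define
$$\Gamma_\alpha e_{t,j}=\xi_{\alpha,t,j},\qquad \mathbf W_\alpha=\Gamma_\alpha+\Gamma_{\bar\alpha}^*.\tag{2}$$
The $\Gamma_\alpha$ are isometries of $\mathcal H$. Their ranges are mutually orthogonal, jointly Gaussian and independent of $\mathsf X_0$. In (2), the first term is the Gaussian field and the second is the Onsager term.

We will repeatedly use the following property.

**(L)** Let $\mathcal V_\beta\subset\mathcal H$ be closed subspaces, and let $\mathcal F$ be generated by $\mathsf X_0$ and all the $\Gamma_\beta\mathcal V_\beta$. If $\mathsf X\perp\mathcal V_\alpha$, then $\Gamma_\alpha\mathsf X$ is independent of $\mathcal F$. Hence $\Gamma_\alpha^*\mathsf Y\in\mathcal V_\alpha$ for every $\mathcal F$-measurable $\mathsf Y\in\mathcal H$.

The *state* of a program vector is the element of $\mathcal H$ obtained by running the same instructions on $\mathsf X_0$ and $(\mathbf W_\alpha)$.

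**Definition (Limits of vectors).** We write $x\rightsquigarrow\mathsf X$ if, for every $\varepsilon>0$, some program vector $x'$ with state $\mathsf X'$ satisfies $\|\mathsf X-\mathsf X'\|<\varepsilon$ and $\|x-x'\|_n<\varepsilon$ w.h.p.

## 4 Main results

Section 4.1 states the conditioning theorem and the form of state evolution that follows from it. Section 4.2 states the convergence of norms and spectra.

### 4.1 Conditioning without Gaussianity

**Theorem 1 (Exchange).** *Let $W$ be a matrix as in (A1), and let $\zeta\sim\mathcal N(0,I_n)$ be independent of it. Let $u$ be deterministic with $\|u\|_n=1$ and $\|u\|_\infty\le n^{1/4}$. From $(W,\zeta,u)$ and independent randomness one can construct, measurably in $u$, a pair $(W',g)$ with exactly the law of $(W,\zeta)$ such that, uniformly in $u$,*
$$Wu\approx g,\qquad W-W'\approx\begin{cases}(g-\zeta)\otimes u&\text{(i.i.d. type)},\\ (g-\zeta)\otimes u+u\otimes(g-\zeta)&\text{(Wigner type)}.\end{cases}$$

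The proof is in Appendix A. Iterating the theorem gives the following statement, proved in Appendix B.

**Proposition 2 (State evolution).** *Assume (A1) and (A2).*

1. *Every $\mathsf X\in\mathcal H$ satisfies $x\rightsquigarrow\mathsf X$ for some $x$.*
2. *If $x^j\rightsquigarrow\mathsf X_j$ for $j\le k$, then $(x^1,\dots,x^k)\xrightarrow{W_2}(\mathsf X_1,\dots,\mathsf X_k)$.*
3. *In that case $W_\alpha x^j\rightsquigarrow\mathbf W_\alpha\mathsf X_j$. Also $f(x^1,\dots,x^k)\rightsquigarrow f(\mathsf X_1,\dots,\mathsf X_k)$ for every Borel $f$ of at most linear growth that is almost surely continuous at $(\mathsf X_1,\dots,\mathsf X_k)$.*

Below, an *algorithm* is a finite composition of the operations in item 3 and of multiplications by random scalars that converge to constants.

### 4.2 Strong state evolution

Fix vectors $d^j\rightsquigarrow\Delta_j$, $j\le m$, where each $\Delta_j$ is bounded. Let $\nu$ be the law of $(\Delta_1,\dots,\Delta_m)$ and let $K$ be its support. Write $d_i=(d_i^1,\dots,d_i^m)$.

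**(A3)** $\max_{i\le n}\operatorname{dist}(d_i,K)\to0$.

A *polynomial* $P$ is a $b\times b$ block matrix, with $b$ fixed. Its blocks are fixed real linear combinations of products of the matrices
$$W_\alpha,\qquad D_j=\operatorname{diag}(d^j),\qquad y\otimes x\quad(x\rightsquigarrow\mathsf X,\ y\rightsquigarrow\mathsf Y).$$
We attach two objects to $P$.

- The *limit operator* $\mathbf P$ acts on $\mathcal H^b$. It is obtained by substituting $\mathbf W_\alpha$, multiplication by $\Delta_j$, and $\mathsf Y\otimes\mathsf X:\mathsf Z\mapsto\mathbb E[\mathsf X\mathsf Z]\,\mathsf Y$.
- The *free model* $P^\circ$ is obtained by substituting $w_\alpha$, $\Delta_j$ and $0$. Here the $w_\alpha$ are free standard circular or semicircular elements, according to type, with $w_{\bar\alpha}=w_\alpha^*$. They are free from the $\Delta_j$ with respect to a faithful trace $\tau$.

Neither object depends on the laws of the entries.

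**Theorem 3 (Strong state evolution).** *Under (A1)–(A3), every polynomial satisfies*
$$\|P\|\to\|\mathbf P\|,\qquad \|\mathbf P\|_{\rm ess}=\|P^\circ\|.$$

For a random block matrix $M$, write $M\rightsquigarrow\mathbf M$ if for every $\varepsilon>0$ some polynomial has $\|\mathbf M-\mathbf P\|<\varepsilon$ and $\|M-P\|<\varepsilon$ w.h.p. By Theorem 3, the corresponding $P^\circ$ converge to an element $M^\circ$, and both conclusions of the theorem hold for $M$. The relation is preserved by sums, products, transposes and convergent random scalars. By the Weierstrass theorem, it is also preserved by continuous functions of symmetric matrices.

**Corollary 4 (Spectrum and eigenvectors).** *Assume (A1)–(A3), and let $M\rightsquigarrow\mathbf M$ with $M$ symmetric.*

1. *$\operatorname{spec}M\to\operatorname{spec}\mathbf M$ in Hausdorff distance.*
2. *The essential spectrum of $\mathbf M$ equals $\operatorname{spec}M^\circ$.*
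3. *Let $\lambda\in\operatorname{spec}\mathbf M\setminus\operatorname{spec}M^\circ$. Let $\Psi_1,\dots,\Psi_l$ be an orthonormal basis of its eigenspace, and let $\psi^j\rightsquigarrow\Psi_j$. For small $\varepsilon>0$, w.h.p. $M$ has exactly $l$ eigenvalues within $\varepsilon$ of $\lambda$. Their spectral projection is $\approx\sum_j\psi^j\otimes\psi^j$.*

Theorem 3 and Corollary 4 are proved in Appendix C.

**Remark (Necessity).** Without the tail condition, $\|W_\alpha\|$ does not converge to $\|\mathbf W_\alpha\|=2$ (Fact E.1). If Theorem 3 holds for polynomials in the $D_j$ alone, then approximating $\operatorname{dist}(\cdot,K)$ by polynomials gives (A3). Thus, under (A1) and (A2), norms converge for all polynomials if and only if they converge for the diagonal ones.

**Remark (Haar matrices).** Let $G$ be Gaussian of i.i.d. type. In [ZJVM26, Appendix D], a Haar matrix $O\in\mathbb{SO}(n)$ is coupled with $G$ so that $O\approx F((G-G^\top)/\sqrt2)$, where
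$$F(\mathrm ix)=\exp\Big(\mathrm i\int_0^x\sqrt{(4-t^2)_+}\,dt\Big).$$
On $\mathrm i[-3,3]$, the function $F$ is a uniform limit of real polynomials. Hence $O$ has a limit operator, and our results also cover algorithms and polynomials that use independent Haar matrices.

## 5 Heuristics and proof overview

### 5.1 Exchanging a product with a Gaussian vector

For a Gaussian matrix of i.i.d. type, Theorem 1 holds with $g=Wu$ and $W'=W-(g-\zeta)\otimes u$. This is the time-$\pi/2$ map of the oscillator
$$\dot W=p\otimes u,\qquad \dot p=-Wu,\qquad p_0=\zeta,$$
with $g=-p_{\pi/2}$. A discrete entry cannot move at a small velocity, but it can jump at a small rate. We choose rates that preserve the law of $(W,p)$ exactly and give the correct velocity on average. Only a vanishing fraction of the entries jump, and the resulting noise has small operator norm. The one-sided form of the rates is borrowed from the zig-zag sampler [BFR19].

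### 5.2 Proof overview of Theorem 3

Repeated exchanges write $W$ as a fresh copy $W'$ plus a finite-rank term. The diagonal matrices are then close to matrices independent of $W'$, but only in $\|\cdot\|_n$, which does not control operator norms. We bridge this gap by making strong freeness uniform over a small $\|\cdot\|_n$-ball.

Now suppose that $P$ had a singular value above $\|\mathbf P\|$. Power iteration shows that its singular vector is asymptotically orthogonal to every program vector. On such a vector the finite-rank term vanishes, so the singular value is at most $\|P^\circ\|$. A computation with (2) gives $\|P^\circ\|\le\|\mathbf P\|$, a contradiction.

## 6 Examples

The corollaries of this section are proved in Appendix D.

### 6.1 Outliers of trained weights

Let $W=W_\alpha$ be of i.i.d. type. Consider an algorithm that accesses $W$ only through $Wx^1,W^\top y^1,\dots,Wx^k,W^\top y^k$, in this order. Let $x^j\rightsquigarrow\mathsf X_j$ and $y^j\rightsquigarrow\mathsf Y_j$, and let $C^x,C^y$ be the Gram matrices of these limits. By (L) there are triangular *response matrices* with
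$$\Gamma_{\bar\alpha}^*\mathsf X_j=\sum_{i<j}R^x_{ji}\mathsf Y_i,\qquad \Gamma_\alpha^*\mathsf Y_j=\sum_{i\le j}R^y_{ji}\mathsf X_i.$$
For smooth updates, Stein's lemma allows us to take the usual expected partial derivatives. Define
$$J=\begin{pmatrix}0&I\\I&0\end{pmatrix},\quad R=\begin{pmatrix}R^y&0\\0&R^x\end{pmatrix},\quad C=\begin{pmatrix}C^y&0\\0&C^x\end{pmatrix},$$
$$\mathcal P(s)=(I-sJR)(I-sJR^\top)-sJC.$$

**Corollary 5.** *Under (A1) and (A2), the set of singular values of $W+\sum_{j\le k}y^j\otimes x^j$ converges to*
$$[0,2]\ \cup\ \{s+1/s:\ 0<s<1,\ \det\mathcal P(s)=0\}.$$
*Exactly $\dim\ker\mathcal P(s)$ singular values converge to each outlier $s+1/s$.*

At unit aspect ratio and variance, this equation is equivalent to the prediction [LPB26, Result 1].

Corollary 5 applies to every hidden matrix of the network
$$h^1=V\xi,\quad x^l=\phi(h^l),\quad h^{l+1}=W^{l+1}x^l,\quad f(\xi)=\langle a,x^L\rangle_n.\tag{3}$$
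Here the depth $L\ge2$ and the input dimension are fixed. Initially $V$ is standard Gaussian, $a$ is i.i.d. with finite variance, and the $W^l$ are of i.i.d. type, all independent. Training consists of finitely many gradient steps on fixed finite batches with $C^2$ losses. Gradients are taken in the norm
$$\|V\|_n^2+\sum_l\|W^l\|_F^2+\|a\|_n^2,\tag{4}$$
which is the maximal update parametrization [YH21]. If $\phi'$ is bounded and continuous, training is an algorithm of the above form. The $x^j$ are activations and the $y^j$ are scaled backpropagated errors.

### 6.2 Hessians along gradient descent

Let $X\in\mathbb R^{n_1\times n_0}$ with $n_1/n_0\to\delta\in(0,\infty)$. Let the entries of $\sqrt{n_0}X$ be i.i.d. as in (A1). Let $\Theta_*\in\mathbb R^{n_0\times k}$ and $\Theta^0\in\mathbb R^{n_0\times b}$ have a joint $W_2$ limit, and let the noise $\epsilon_i$ be i.i.d. with finite variance. All of these are independent of $X$. Consider
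$$\mathcal R(\Theta)=\sum_{i\le n_1}\ell\big((X\Theta)_i;(X\Theta_*)_i,\epsilon_i\big),\qquad \Theta^{t+1}=\Theta^t-\eta\nabla\mathcal R(\Theta^t).$$
Write $\ell'$ and $\ell''$ for the gradient and Hessian of $\ell$ in its first argument.

**Corollary 6.** *Suppose that $\ell'$ is bounded and jointly Lipschitz, and that $\ell''$ is continuous. Fix $t$ such that the limiting Gram matrix of $(\Theta_*,\Theta^t)$ is nonsingular. Then all conclusions of Corollary 4 hold for $\nabla^2\mathcal R(\Theta^t)$. In particular, its limiting spectrum, its outlier multiplicities, and the overlaps of its outlier eigenspaces with $\Theta_*$ are the same as for Gaussian data.*

### 6.3 Sharpness of deep ReLU networks

Take $\phi(h)=\max(h,0)$ in (3). The *sharpness* is the top eigenvalue, with respect to (4), of the Hessian of $\sum_\mu\ell_\mu(f(\xi_\mu))$ on a finite evaluation batch. Derivatives use $\phi'=\mathbf 1_{(0,\infty)}$ and $\phi''=0$. This is the ordinary Hessian whenever no preactivation vanishes.

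**Corollary 7.** *Suppose that the inputs of all training steps and of the evaluation batch, listed with repetitions, are linearly independent. Then the sharpness after training converges to a finite constant. This constant does not depend on the entry laws of the $W^l$.*

## 7 Discussion

**Long horizons.** The number of steps is fixed throughout. In particular, Corollary 7 does not explain the agreement across widths over long training runs that is reported in [NMHO24].

**Unbounded diagonals.** For smooth activations, the Hessian of (3) contains diagonal factors proportional to backpropagated errors. These factors are in general unbounded, so Theorem 3 does not apply to that Hessian.

## A Proof of Theorem 1

Let $\mu$ be the entry law. Until Section A.4 we assume that $\mu$ has finite support, and constants $C$ may depend on $\mu$.

### A.1 An invariant jump process

Write $\sqrt n\,W=\sum_eA_eB_e$, and let $E_{ij}$ denote the matrix units. For i.i.d. type, $e=(i,j)$ and $B_e=E_{ij}$. For Wigner type, $i<j$ and $B_e=E_{ij}+E_{ji}$. Set
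$$\theta_e(p)=p^\top B_eu/\sqrt n,\qquad r_\theta(a,a')=\frac{|\theta|\,|a|\,|a'|\,\mu(a')}{\mathbb EA_+}\,\mathbf 1\{\theta a<0<\theta a'\}.$$

Start from $(W_0,p_0)=(W,\zeta)$. Let $\dot p_t=-W_tu$, and let each entry $A_e$ jump from $a$ to $a'$ at rate $r_{\theta_e(p_t)}(a,a')$. Given $p_0$, the rates are bounded on bounded time intervals, so there is no explosion.

**Lemma A.1.** *For every $T$, both $(W_T,-p_T)$ and $(W_T,p_T)$ have the law of $(W,\zeta)$.*

*Proof.* Since $\mathbb EA_+=\mathbb EA_-$, the total jump rate is $\Lambda(W,p)=\sum_e(\theta_e(p)A_e)_-$. Therefore
$$\Lambda(W_t,p_t)-\Lambda(W_t,-p_t)=-p_t^\top W_tu=\frac{d}{dt}\frac{\|p_t\|_2^2}2.\tag{5}$$
The rates also satisfy
$$\mu(a)\,r_\theta(a,a')=\mu(a')\,r_{-\theta}(a',a).\tag{6}$$

Consider a path on $[0,T]$ in which entry $e_l$ jumps from $a_l$ to $a_l'$ at time $t_l$. Use counting measure for the successive matrices, and Lebesgue measure for $p_0$ and the jump times. The density of the path is
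$$\prod_e\mu(A_e(0))\cdot\frac{e^{-\|p_0\|_2^2/2}}{(2\pi)^{n/2}}\cdot\prod_lr_{\theta_{e_l}(p_{t_l})}(a_l,a'_l)\cdot\exp\Big(-\int_0^T\Lambda(W_t,p_t)\,dt\Big).$$

The reversed path $(W_{T-t},-p_{T-t})$ obeys the same differential equation. Reversal preserves the reference measure, because $p_T$ is a translate of $p_0$ once the matrices and jump times are fixed. It preserves the density by (5) and (6). This proves the claim for $(W_T,-p_T)$. The other claim follows from the symmetry of the Gaussian law. ∎

### A.2 The displacement has low rank

Let $q_t=\int_0^tp_s\,ds$. Define $Z_t$ by
$$W_t-W_0=q_t\otimes u\ [+\,u\otimes q_t]+Z_t,\tag{7}$$
where the bracketed term is present for Wigner type only.

**Lemma A.2.** $\sup_{t\le\pi/2}\mathbb E\|Z_t\|\le Cn^{-1/8}\log n$.

*Proof.* Put $\theta^*_s=\max_e|\theta_e(p_s)|\le2n^{-1/4}\|p_s\|_\infty$. Lemma A.1 gives $\mathbb E\theta_s^*\le Cn^{-1/4}\sqrt{\log n}$.

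The drift of one entry is $\beta(\theta,a)=\sum_{a'}r_\theta(a,a')(a'-a)$, and $|\beta|\le C|\theta|$. For $\theta>0$,
$$\beta(\theta,a)=\theta a_-\Big(\frac{\mathbb EA_+^2}{\mathbb EA_+}-a\Big),\qquad\text{so}\qquad\mathbb E\beta(\theta,A)=\theta(\mathbb EA_+^2+\mathbb EA_-^2)=\theta.$$
The case $\theta<0$ is symmetric. Decompose
$$\sqrt n(W_t-W_0)=\int_0^t\sum_e\theta_eB_e\,ds+\int_0^t\sum_e\big(\beta(\theta_e,A_e)-\theta_e\big)B_e\,ds+M_t,$$
where $M_t$ is the compensated sum of jumps.

*First term.* After division by $\sqrt n$, it equals the low-rank term of (7), with the diagonal deleted in the Wigner case. That diagonal has norm at most $2\|q_t\|_\infty\|u\|_\infty/n$, which is negligible.

*Second term.* Fix $s$ and condition on $p_s$. By Lemma A.1, the integrand has independent centered entries, up to symmetry, bounded by $C\theta^*_s$. The standard net bound shows that its expected norm is at most $C\sqrt n\,\mathbb E\theta_s^*\le Cn^{1/4}\sqrt{\log n}$.

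*Third term.* We use the trace exponential method. Let a hat denote the symmetric $2n\times2n$ dilation, and set $\Phi_t=\operatorname{tr}e^{\lambda\hat M_t}$ with $\lambda=n^{-3/8}$. For symmetric $S,T$ with $\|T\|\le1$, the Golden–Thompson inequality gives
$$\operatorname{tr}e^{S+T}-\operatorname{tr}e^S-\operatorname{tr}(e^ST)\le\operatorname{tr}(e^ST^2).$$
Since $\sum_e\hat B_e^2\preceq nI$, the drift of $\Phi_t$ is at most $C\lambda^2n\theta_t^*\Phi_t$ for large $n$. Hence $\Phi_t\exp(-C\lambda^2n\int_0^t\theta_s^*ds)$ is a supermartingale started at $2n$. By Jensen's inequality,
$$\lambda\,\mathbb E\|M_t\|\le\mathbb E\log\Phi_t\le\log(2n)+C\lambda^2n^{3/4}\sqrt{\log n}.$$
Thus $\mathbb E\|M_t\|\le Cn^{3/8}\log n$. Dividing the three bounds by $\sqrt n$ proves the lemma. ∎

### A.3 A quarter turn

Apply (7) to $u$. Since $\|u\|_n=1$,
$$\ddot q_t=-Wu-q_t-\rho_t,\qquad q_0=0,\qquad\dot q_0=\zeta,$$
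where $\rho_t=Z_tu\ [+\,\langle q_t,u\rangle_nu]$. Lemma A.1 gives $\mathbb E|\langle q_t,u\rangle_n|\le t/\sqrt n$. With Lemma A.2, this shows $\sup_{t\le\pi/2}\mathbb E\|\rho_t\|_n\to0$ uniformly in $u$. Solving the equation,
$$q_t=\zeta\sin t+Wu\,(\cos t-1)-\int_0^t\sin(t-s)\rho_s\,ds.$$
Therefore $q_{\pi/2}\approx\zeta-Wu$ and $p_{\pi/2}\approx-Wu$. Set $W'=W_{\pi/2}$ and $g=-p_{\pi/2}$. Lemma A.1 and (7) prove the theorem for finitely supported $\mu$.

### A.4 General entries

Given $\varepsilon>0$, choose a finitely valued function $\kappa$ with
$$\mathbb E\kappa(A)=0,\qquad \mathbb E\kappa(A)^2=1,\qquad \mathbb E(A-\kappa(A))^2\le\varepsilon^2.$$
Run the construction on the entries $\kappa(A_e)$, obtaining entries $\tilde A'_e$ and a vector $g$. Draw the $A'_e$ independently from the law of $A$ conditioned on $\kappa(A)=\tilde A_e'$. The resulting pair $(W',g)$ has the law of $(W,\zeta)$.

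By Fact E.1, each of $W$ and $W'$ lies within $2\varepsilon+o_{\mathbb P}(1)$ of its quantized version. The laws of these two errors do not depend on $u$. Letting $\varepsilon=\varepsilon_n\to0$ slowly enough completes the proof. ∎

## B Proof of Proposition 2

A *scheme* is a list $(\alpha_s,f_s)_{s\le k}$ of labels and Lipschitz functions. It defines
$$\mathsf U_s=f_s(\mathsf X_0,\mathsf G_1,\dots,\mathsf G_{s-1}),\qquad\mathsf G_s=\Gamma_{\alpha_s}\mathsf U_s,$$
and we require $\mathbb E\mathsf U_r\mathsf U_s=\delta_{rs}$ whenever $\alpha_r=\alpha_s$. The $\mathsf G_s$ are then i.i.d. standard Gaussians independent of $\mathsf X_0$. By (L),
$$\mathbf W_{\alpha_s}\mathsf U_s=\mathsf G_s+\sum_{r<s:\,\alpha_r=\bar\alpha_s}\mathbb E[\mathsf U_s\mathsf G_r]\,\mathsf U_r.\tag{8}$$
Define the corresponding AMP iteration by
$$u^s=f_s(x^0,z^1,\dots,z^{s-1}),\qquad z^s=W_{\alpha_s}u^s-\sum_{r<s:\,\alpha_r=\bar\alpha_s}\mathbb E[\mathsf U_s\mathsf G_r]\,u^r.\tag{9}$$

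**Lemma B.1 (Decoupling).** *For every scheme, an extension of the probability space carries standard Gaussian vectors $\zeta^s,g^s$ and a copy $(W'_\alpha)$ of $(W_\alpha)$ with the following properties.*

1. *The $\zeta^s$ are independent of the whole original space.*
2. *The objects $x^0,g^1,\dots,g^k,(W'_\alpha)$ are independent.*
3. *We have $z^s\approx g^s$ for all $s$, and*
$$W_\alpha-W'_\alpha\approx\sum_{s:\,\alpha_s=\alpha}(z^s-\zeta^s)\otimes u^s+\sum_{s:\,\alpha_s=\bar\alpha}u^s\otimes(z^s-\zeta^s).\tag{10}$$

*In particular, $(x^0,z^1,\dots,z^k)\xrightarrow{W_2}(\mathsf X_0,\mathsf G_1,\dots,\mathsf G_k)$.*

*Proof.* The last assertion follows from items 2 and 3 and the law of large numbers. We prove the items by induction. For $k=0$, take $W'=W$.

Assume the lemma for $k-1$ steps. The vector $f_k(x^0,g^1,\dots,g^{k-1})$ is $\approx u^k$. It converges in $W_2$ to $\mathsf U_k$, and $\mathbb E\mathsf U_k^2=1$. Truncate it at level $n^{1/4}/2$ and normalize it. If the truncated vector has norm below $1/2$, use the all-ones vector instead. This gives $\tilde u\approx u^k$ with $\|\tilde u\|_n=1$ and $\|\tilde u\|_\infty\le n^{1/4}$.

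Condition on $(x^0,g^1,\dots,g^{k-1})$, which fixes $\tilde u$. Apply Theorem 1 to $W'_{\alpha_k}$, $\tilde u$ and a new vector $\zeta^k$. The conditional law of the output is always the same product law. So items 1 and 2 hold with the new vector $g^k$, and with the new matrix in place of $W'_{\alpha_k}$.

Now apply (10), for $k-1$ steps, to $u^k$:
$$W_{\alpha_k}u^k\approx g^k+\sum_{r<k:\,\alpha_r=\alpha_k}\langle u^r,u^k\rangle_n(z^r-\zeta^r)+\sum_{r<k:\,\alpha_r=\bar\alpha_k}\langle z^r-\zeta^r,u^k\rangle_n\,u^r.$$
In the first sum, $\langle u^r,u^k\rangle_n\to0$. In the second, $\langle z^r,u^k\rangle_n\to\mathbb E[\mathsf G_r\mathsf U_k]$. Also $\langle\zeta^r,u^k\rangle_n\to0$, because $u^k$ is defined on the original space. Hence $z^k\approx g^k$. Adding the displacement from Theorem 1 gives (10) for $k$ steps. ∎

**Lemma B.2 (Normal form).** *For every program there is a scheme with the following property. For each program vector $x$ with state $\mathsf X$, some Lipschitz $F$ satisfies*
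$$x\approx F(x^0,z^1,\dots,z^k),\qquad\mathsf X=F(\mathsf X_0,\mathsf G_1,\dots,\mathsf G_k).$$

*Proof.* We induct on the instructions. Entrywise steps are handled by composition. For a product $W_\alpha x$, write
$$\mathsf X=\sum_{r:\,\alpha_r=\alpha}c_r\mathsf U_r+\mathsf X^\perp$$
with $\mathsf X^\perp$ orthogonal to these $\mathsf U_r$. If $\mathsf X^\perp\ne0$, append a step with label $\alpha$ and $\mathsf U_{k+1}=\mathsf X^\perp/\|\mathsf X^\perp\|$. We may therefore assume $\mathsf X^\perp=0$.

Lemma B.1 then gives $x\approx\sum c_ru^r$. Since $\|W_\alpha\|\to2$, we get $W_\alpha x\approx\sum c_rW_\alpha u^r$. Equations (8) and (9) complete the step. ∎

*Proof of Proposition 2.* The two lemmas give item 2 for program vectors. It extends to all limits because $\|\cdot\|_n$ dominates the $W_2$ distance between empirical laws.

Item 3 is immediate for $W_\alpha$ and for Lipschitz $f$. For general $f$, choose a Lipschitz $f_\varepsilon$ with $\|(f-f_\varepsilon)(\mathsf X_1,\dots,\mathsf X_k)\|<\varepsilon$. The function $(f-f_\varepsilon)^2$ has quadratic growth and is almost surely continuous. So item 2 gives $\|(f-f_\varepsilon)(x^1,\dots,x^k)\|_n<\varepsilon$ w.h.p.

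For item 1, let $\mathcal H'$ be the closure of the set of states. It contains $\mathcal H_0$, and it is stable under Lipschitz functions and under each $\mathbf W_\alpha$. Suppose $\mathcal H_t\subset\mathcal H'$. For $\mathsf X\in\mathcal H_t$, property (L) gives $\Gamma_{\bar\alpha}^*\mathsf X\in\mathcal H_{t-1}$, so $\Gamma_\alpha\mathsf X\in\mathcal H'$. Hence $\mathcal H_{t+1}\subset\mathcal H'$, and states are dense in $\mathcal H$.

Given $\mathsf X$, choose program vectors $x_l$ whose states tend to $\mathsf X$. By item 2, $x_{l(n)}\rightsquigarrow\mathsf X$ if $l(n)\to\infty$ slowly enough. ∎

## C Proof of Theorem 3 and Corollary 4

Replace each $d_i$ by a nearest point of $K$. By (A3), this changes every polynomial by $o_{\mathbb P}(1)$ in norm. So we assume $d\in K^n$. Proposition 2 then shows that $x\rightsquigarrow\mathsf X$ implies $Px\rightsquigarrow\mathbf P\mathsf X$.

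### C.1 The free model inside the limit operator

**Lemma C.1.** $\|P^\circ\|\le\|\mathbf P\|_{\rm ess}$.

*Proof.* Enumerate the Gaussians of Section 3.3 as $\xi_1,\xi_2,\dots$. For a bounded random variable $a$, we claim that
$$\Gamma_\alpha^*\,a\,\Gamma_\beta=\delta_{\alpha\beta}\,\mathbb E[a]\,I+\text{compact}.\tag{11}$$
Indeed, the matrix entries of the remainder have the form $\mathbb E[a(\xi_i\xi_j-\delta_{ij})]$. They are square summable by Bessel's inequality. Without the compact term, (11) is the relation that characterizes free creation operators [Shl98].

Consider the orthonormal sequence $\Omega_j=(\xi_j^2-1)/\sqrt2$. As $j\to\infty$,
$$\mathbb E[a\Omega_j^2]\to\mathbb E a,\qquad\|\Gamma_\alpha^*(a\Omega_j)\|\to0.\tag{12}$$
If $a$ depends on $\mathsf X_0$ and finitely many $\xi_i$, both statements are exact for large $j$. The general case follows by approximating $a$ in $L^4$.

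Take a word $a_0\mathbf W_{\alpha_1}a_1\cdots\mathbf W_{\alpha_l}a_l$ and expand it using (2). Contract factors $\Gamma^*a\Gamma$ by (11) for as long as possible. Modulo compact operators, each term becomes a word in which every $\Gamma$ lies to the left of every $\Gamma^*$. By (12), its expectation in the vector $\Omega_j$ tends to zero unless no $\Gamma$ or $\Gamma^*$ remains.

The surviving terms correspond to noncrossing pairings that match each label $\alpha$ with $\bar\alpha$. The weight of a pairing is the product, over the blocks of its Kreweras complement, of the expectation of the product of the $a_i$ in that block. The sum of these weights is $\tau(a_0w_{\alpha_1}\cdots w_{\alpha_l}a_l)$ [NS06, Lecture 14]. Monomials with a rank-one factor are compact and contribute nothing.

Apply this to the diagonal blocks of $(\mathbf P^*\mathbf P)^l$. Since $\Omega_j\to0$ weakly,
$$(\tfrac1b\operatorname{tr}\otimes\tau)\big((P^{\circ*}P^\circ)^l\big)\le\|\mathbf P\|_{\rm ess}^{2l}.$$
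Take $2l$-th roots, let $l\to\infty$, and use that the trace is faithful. ∎

### C.2 Uniform strong freeness

Write $\nu_d$ for the empirical law of the rows of $d$.

**Lemma C.2.** *Let $Q(W,d)$ be a polynomial without rank-one factors, and let $\eta>0$. There is $\varepsilon>0$ with the following property. If $\tilde d\in\mathbb R^{n\times m}$ is independent of $(W_\alpha)$, then w.h.p.*
$$\|Q(W,d)\|\le\|Q^\circ\|+4\eta$$
*simultaneously for all $d\in K^n$ with $\|d-\tilde d\|_n\le\varepsilon$ and $W_2(\nu_d,\nu)\le\varepsilon$.*

*Proof.* **Step 1: smooth entries.** Realize each entry as a function of a standard Gaussian variable. Approximate this function in $L^2$ by a bounded Lipschitz function with mean zero and variance one. By Fact E.1, a good enough approximation changes $\|Q(W,d)\|$ by at most $\eta$ w.h.p., uniformly over $d\in K^n$. From now on the entries have this form.

**Step 2: one deterministic array.** Let $d\in K^n$ be deterministic with $\nu_d\to\nu$. Since $K=\operatorname{supp}\nu$, traces and norms of polynomials in $(D_j)$ converge to those in $(\Delta_j)$. We claim that
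$$\limsup_n\|Q(W,d)\|\le\|Q^\circ\|\quad\text{almost surely.}\tag{13}$$
For Gaussian entries and scalar coefficients this is Fact E.2, because a Gaussian matrix of Wigner type is $(G+G^\top)/\sqrt2$ with its diagonal deleted. Fact E.3 then gives the spectral inclusion for every self-adjoint linear pencil in the Gaussian model.

For the same pencil with our bounded entries, Fact E.4 applies with $\sigma=O(1)$ and $\sigma_*,R=O(n^{-1/2})$. Taking $t=4\log n$ transfers the inclusion almost surely. A second use of Fact E.3 gives (13).

**Step 3: exponential tails.** Let $[W_\alpha]$ be the projection of $W_\alpha$, in Frobenius norm, onto the convex set $\{\|\cdot\|\le3\}$. Set $F(d)=\|Q([W],d)\|$. We have $[W]=W$ w.h.p.

By (13) and a subsequence argument, there is $\varepsilon_0>0$ with the following property. For all large $n$, the median of $F(d)$ is at most $\|Q^\circ\|+\eta$ whenever $d\in K^n$ and $W_2(\nu_d,\nu)\le\varepsilon_0$.

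As a function of the underlying Gaussians, $F(d)$ is $C/\sqrt n$-Lipschitz, uniformly over $d\in K^n$. So for these $d$, Gaussian concentration gives
$$\mathbb P\big(F(d)>\|Q^\circ\|+2\eta\big)\le e^{-cn}.\tag{14}$$

**Step 4: a small net.** Choose $\gamma>0$ such that $|F(d)-F(d')|\le\eta$ whenever $d,d'\in K^n$ and $\max_i|d_i-d_i'|\le2\gamma$. Partition $K$ into $N_\gamma$ cells of diameter at most $2\gamma$.

Condition on $\tilde d$. For each $d$ allowed in the lemma, record the set $\{i:|d_i-\tilde d_i|>\gamma\}$, and the cell of $d_i$ for each $i$ in this set. Two arrays with the same record differ by at most $2\gamma$ in every row. The number of records is at most
$$\sum_{l\le\varepsilon^2n/\gamma^2}\binom nlN_\gamma^l\le e^{cn/2},$$
provided that $\varepsilon\le\varepsilon_0$ is small enough. Such a choice is possible because $c$ and $\gamma$ do not depend on $\varepsilon$. Apply (14) to one representative of each record and take a union bound. ∎

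### C.3 Vectors orthogonal to the iterates

**Lemma C.3.** *For every polynomial $P$ and every $\eta>0$ there is a finite set $\mathcal E\subset\mathcal H$ with the following property. Let $v=(v^1,\dots,v^b)$ be random with $\|v\|_n=O_{\mathbb P}(1)$. Suppose that $\langle x,v^i\rangle_n\to0$ for all $i$ whenever $x\rightsquigarrow\mathsf X\in\mathcal E$. Then*
$$\|Pv\|_n\le(\|P^\circ\|+4\eta)\|v\|_n+o_{\mathbb P}(1).$$

*Proof.* Let $Q$ be obtained from $P$ by deleting the monomials that have a rank-one factor. Then $Q^\circ=P^\circ$. Take $\varepsilon$ from Lemma C.2.

By Lemma B.2, there are a scheme and a Lipschitz $F$ such that $\|d-F(x^0,z^1,\dots,z^k)\|_n<\varepsilon/2$ w.h.p. Apply Lemma B.1 to this scheme. The array $\tilde d=F(x^0,g^1,\dots,g^k)$ is independent of $W'$ and is within $\varepsilon$ of $d$ w.h.p. Since also $\nu_d\to\nu$, Lemma C.2 gives
$$\|Q(W',d)\|\le\|P^\circ\|+4\eta\quad\text{w.h.p.}$$

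It remains to choose $\mathcal E$ so that $Pv\approx Q(W',d)v$. For a factor $T$ of a monomial, define $T'$ by replacing $W_\alpha$ with $W_\alpha'$, keeping $D_j$, and replacing a rank-one factor with $0$. Then
$$T_1\cdots T_l-T_1'\cdots T_l'=\sum_jT_1'\cdots T'_{j-1}(T_j-T_j')S_j,\qquad S_j=T_{j+1}\cdots T_l.$$
By (10), each $T_j-T'_j$ is $\approx$ a finite sum of terms $y\otimes x$ with $\|y\|_n=O_{\mathbb P}(1)$. In each term, either $x$ has a limit in $\mathcal H$ or $x=\zeta^s$. It suffices to show $\langle x,S_jv^i\rangle_n\to0$ for each such term.

If $x=\zeta^s$, this holds because $S_jv^i$ is defined on the original space and is therefore independent of $\zeta^s$. Otherwise $S_j^\top x$ has a limit in $\mathcal H$. We let $\mathcal E$ be the finite set of these limits. ∎

### C.4 Conclusion

*Proof of Theorem 3.* For any $\mathsf X\in\mathcal H^b$, choose $x\rightsquigarrow\mathsf X$. Then $\|x\|_n\to\|\mathsf X\|$ and $\|Px\|_n\to\|\mathbf P\mathsf X\|$. This gives $\|P\|\ge\|\mathbf P\|-o_{\mathbb P}(1)$.

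For the upper bound, fix $\eta>0$ and put $\lambda=\|\mathbf P\|+5\eta$. On the event $\{\|P\|\ge\lambda\}$, let $v$ be a top eigenvector of $P^\top P$ with $\|v\|_n=1$. Off this event, let $v=0$. For any $x\rightsquigarrow\mathsf X$ and any $l$,
$$|\langle v,x\rangle_n|\le\lambda^{-2l}\|(P^\top P)^lx\|_n\le(\|\mathbf P\|/\lambda)^{2l}\|\mathsf X\|+o_{\mathbb P}(1).$$
Since $l$ is arbitrary, $\langle v,x\rangle_n\to0$. Lemmas C.3 and C.1 now give
$$\|Pv\|_n\le\|\mathbf P\|+4\eta+o_{\mathbb P}(1).$$
On the event $\{\|P\|\ge\lambda\}$, the left side is at least $\lambda$. So the probability of this event tends to zero.

Finally, let $\mathcal E$ be as in Lemma C.3, and let $\mathsf X\in\mathcal H^b$ have all components orthogonal to $\mathcal E$. Applying the lemma to $v\rightsquigarrow\mathsf X$ gives $\|\mathbf P\mathsf X\|\le(\|P^\circ\|+4\eta)\|\mathsf X\|$. Such $\mathsf X$ form a subspace of finite codimension, so $\|\mathbf P\|_{\rm ess}\le\|P^\circ\|+4\eta$. Together with Lemma C.1, this proves the second assertion. ∎

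*Proof of Corollary 4.* For every continuous $f$,
$$\|f(M)\|\to\|f(\mathbf M)\|,\qquad\|f(\mathbf M)\|_{\rm ess}=\|f(M^\circ)\|.$$
The second identity gives item 2. For item 1, take $f=\operatorname{dist}(\cdot,\operatorname{spec}\mathbf M)$, and then bump functions centered on a finite net of $\operatorname{spec}\mathbf M$.

For item 3, take $f$ equal to $1$ near $\lambda$ and to $0$ near the rest of $\operatorname{spec}\mathbf M$. By item 1, $f(M)$ is w.h.p. the spectral projection in question. The limit operator of $f(M)-\sum_j\psi^j\otimes\psi^j$ is zero, so its norm tends to zero. The $\psi^j$ are asymptotically orthonormal, so the projection has rank $l$ w.h.p. ∎

## D Details of examples

By (L) and induction, every limit computed by an algorithm is measurable with respect to $\mathsf X_0$ and the variables $\Gamma_\beta\mathsf Y$ of the products performed so far. Moreover, the Onsager term of a product with $W_\alpha$ lies in the span of the limits of the vectors previously multiplied by $W_{\bar\alpha}$. We use both facts below.

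### D.1 Proof of Corollary 5

There are no diagonal factors, so (A3) is vacuous. On $\mathcal H^2$, define the isometry $\mathbf L(\mathsf Y,\mathsf X)=(\Gamma_\alpha\mathsf X,\Gamma_{\bar\alpha}\mathsf Y)$. Define $\mathbf Z:\mathbb R^{2k}\to\mathcal H^2$ by
$$\mathbf Z(c,c')=\Big(\sum_jc_j\mathsf Y_j,\ \sum_jc_j'\mathsf X_j\Big).$$
Then $\mathbf Z^*\mathbf Z=C$ and $\mathbf L^*\mathbf Z=\mathbf ZJR^\top$. The matrix $JR^\top$ is nilpotent, since it is strictly triangular in the order $\mathsf X_1,\mathsf Y_1,\mathsf X_2,\dots$.

The symmetric dilation of $W+\sum_jy^j\otimes x^j$ has limit operator $\mathbf L+\mathbf L^*+\mathbf ZJ\mathbf Z^*$. Its free model has spectrum $[-2,2]$. For $\lambda=s+1/s$ with $0<s<1$, the identity $\mathbf L^*\mathbf L=I$ gives
$$\lambda-\mathbf L-\mathbf L^*=s^{-1}(I-s\mathbf L^*)(I-s\mathbf L).$$
Therefore
$$G(s):=\mathbf Z^*(\lambda-\mathbf L-\mathbf L^*)^{-1}\mathbf Z=s\,(I-sRJ)^{-1}C\,(I-sJR^\top)^{-1}.$$

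The map $\Psi\mapsto J\mathbf Z^*\Psi$ is a bijection from the $\lambda$-eigenspace onto $\ker(I-JG(s))$. Its inverse is $c\mapsto(\lambda-\mathbf L-\mathbf L^*)^{-1}\mathbf Zc$. Finally,
$$I-JG(s)=(I-sJR)^{-1}\,\mathcal P(s)\,(I-sJR^\top)^{-1}.$$
Corollary 4 completes the proof. ∎

To compare with [LPB26, Result 1], set their aspect ratio and variance to one and put $z=(s+1/s)^2$. Their Stieltjes transform is then $s^2/(1+s^2)$. Rescaling and reordering the blocks of their $4k\times4k$ matrix shows that its determinant is
$$s^{-4k}\det\begin{pmatrix}I-sJ(R+C)&-sJC\\-sJR^\top&I-sJR^\top\end{pmatrix}=s^{-4k}\det\mathcal P(s).$$
The equality follows by subtracting the second block column from the first.

### D.2 Proof of Corollary 6

Let $n=n_0+n_1$, and realize $X$ as $\sqrt{n/n_0}$ times an off-diagonal block of a matrix $W$ of i.i.d. type. Pad all vectors with zeros. Include the indicator $e$ of the sample indices in $x^0$, and set $E=\operatorname{diag}(e)$. Gradient descent is then an algorithm.

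The blocks of the padded Hessian are
$$\frac n{n_0}(I-E)\,W^\top\operatorname{diag}(d^{jj'})\,W\,(I-E),\qquad d^{jj'}=e\cdot\ell''_{jj'}(X\Theta^t;X\Theta_*,\epsilon).$$
Adding a large multiple of $E$ to the diagonal blocks separates the padding from the rest of the spectrum. It remains to check (A3) for $(e,(d^{jj'}))$.

Work conditionally on the event that the limit of $e$ equals one. Let $\mathsf Z_s,\mathsf Z_*,\mathsf N$ be the limits of $X\Theta^s,X\Theta_*,\epsilon$. Each $\mathsf Z_s$ equals a Gaussian field $\mathsf G_s$ plus a fixed linear combination of the $\ell'(\mathsf Z_r;\mathsf Z_*,\mathsf N)$ with $r<s$. Hence
$$\mathsf Z_t=\mathsf G_t+B(\mathsf G_0,\dots,\mathsf G_{t-1},\mathsf Z_*,\mathsf N)$$
for a bounded continuous function $B$. The variables $\mathsf Z_*,\mathsf G_0,\dots,\mathsf G_t$ are jointly Gaussian and independent of $\mathsf N$. By the Gram assumption, $(\mathsf Z_*,\mathsf G_t)$ is nondegenerate.

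Write $(\mathsf G_0,\dots,\mathsf G_{t-1})$ as a linear function of $(\mathsf Z_*,\mathsf G_t)$ plus an independent remainder. Fix the remainder, $\mathsf Z_*$ and $\mathsf N$. The map $\mathsf G_t\mapsto\mathsf Z_t$ is then a bounded continuous perturbation of the identity. By Brouwer's theorem it is onto.

So $(\mathsf Z_t,\mathsf Z_*,\mathsf N)$ has support $\mathbb R^{b+k}\times\operatorname{supp}\mathsf N$. Since $\ell''$ is continuous, almost surely every row of $(e,(d^{jj'}))$ lies in $K$. ∎

### D.3 Proof of Corollary 7

**Nondegeneracy.** Process the inputs one at a time, and each input layer by layer. Let $\mathsf V$ be the limit of the initial $V$. Call the *past* the $\sigma$-field generated by the limit of the initial $a$, the variables $\mathsf V\xi$ for inputs already used, and the Gaussian fields of the products already performed.

We claim that each limiting preactivation is a past-measurable variable plus a nondegenerate Gaussian independent of the past. In the first layer, this Gaussian is $\mathsf V\xi^\perp$, where $\xi^\perp\ne0$ is the component of the new input orthogonal to the earlier inputs.

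Suppose that the claim holds for $\mathsf H^l$. Then $\phi(\mathsf H^l)$ is not measurable with respect to the past preceding $\mathsf H^l$. All variables previously multiplied by $\mathbf W^{l+1}$ are measurable with respect to it. So $\phi(\mathsf H^l)$ has a nonzero component orthogonal to them. By (L), the Gaussian field of this component proves the claim for $\mathsf H^{l+1}$.

In particular, no limiting preactivation has an atom. Inductively, Proposition 2 therefore applies to every use of $\phi'$. The claim also shows that every sign pattern on the evaluation batch has positive probability. Thus the gates $D^l_\mu=\operatorname{diag}(\phi'(h^l_\mu))$ satisfy (A3).

**Reduction to a block matrix.** All weights below are the trained ones. Define
$$\delta_\mu^L=D^L_\mu a,\qquad\delta_\mu^l=D_\mu^l(W^{l+1})^\top\delta^{l+1}_\mu.$$
Let $\mathcal J$ map a parameter direction $(\dot V,(\dot W^l),\dot a)$ to the vectors
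$$b_\mu^1=\dot V\xi_\mu,\quad b_\mu^{l+1}=\dot W^{l+1}x_\mu^l,\quad c^l_\mu=(\dot W^{l+1})^\top\delta_\mu^{l+1}\ \ (l<L),\quad c_\mu^L=\dot a.$$
Put $\dot h^1_\mu=b^1_\mu$ and $\dot h_\mu^{l+1}=b_\mu^{l+1}+W^{l+1}D_\mu^l\dot h_\mu^l$. With the gates frozen, $f(\xi_\mu)$ is multilinear in the parameters. Its first two directional derivatives are
$$\dot f_\mu=\sum_l\langle\delta_\mu^l,b_\mu^l\rangle_n+\langle c_\mu^L,x_\mu^L\rangle_n,\qquad\ddot f_\mu=2\sum_l\langle c_\mu^l,D_\mu^l\dot h_\mu^l\rangle_n.$$
The Hessian form is $\sum_\mu(\ell_\mu''\dot f_\mu^2+\ell_\mu'\ddot f_\mu)$. So the Hessian equals $\mathcal J^*B\mathcal J$, where $B$ is a symmetric polynomial with convergent random coefficients.

In the norm (4), the adjoint of $\dot W\mapsto\dot Wx$ is $y\mapsto y\otimes x$. The adjoint of $\dot W\mapsto\dot W^\top\delta$ is $y\mapsto\delta\otimes y$. Hence every block of $S=\mathcal J\mathcal J^*$ is a convergent scalar times the identity, or has the form $\delta\otimes x$ or $x\otimes\delta$. It follows that $M=S^{1/2}BS^{1/2}$ has a limit operator $\mathbf M$.

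The Hessian and $M$ have the same nonzero eigenvalues. For large $n$ the Hessian also has a kernel, because $\mathcal J$ has rank $O(n)$. By Corollary 4, the sharpness converges to $\max(0,\max\operatorname{spec}\mathbf M)$. ∎

## E Auxiliary lemmas

The following results are quoted from the literature.

**Fact E.1** ([BY88, Sil89]). *Let $W$ be of i.i.d. or Wigner type, with a centered entry law of finite variance $\sigma^2$. Then $\|W\|\to2\sigma$ in probability if and only if $t^4\,\mathbb P(|A|>t)\to0$.*

**Fact E.2.** *Let $G$ be a tuple of independent real Gaussian matrices of i.i.d. type. Let $D$ be a tuple of deterministic real matrices whose polynomials converge in normalized trace and in norm to those of a tuple $\Delta$. Then, almost surely, $\limsup_n\|Q(G,D)\|\le\|Q(c,\Delta)\|$ for every $*$-polynomial $Q$. Here $c$ is a free circular family that is free from $\Delta$.*

The comparison of $Q(G,D)$ with $Q(c,D)$ is the real Ginibre lemma of [ZJVM26, Appendix D], which builds on [FSW21]. The convergence $\|Q(c,D)\|\to\|Q(c,\Delta)\|$ is Shlyakhtenko's theorem in the appendix of [Mal12].

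**Fact E.3** (Linearization, [HT05]). *Let $Y_n$ be a bounded sequence of tuples of matrices, and let $y$ be a tuple in a unital $C^*$-algebra. The following are equivalent.*

1. *$\limsup_n\|Q(Y_n)\|\le\|Q(y)\|$ for all $*$-polynomials with scalar coefficients.*
2. *The same holds for all $*$-polynomials with matrix coefficients.*
3. *For every self-adjoint polynomial $L$ of degree one with matrix coefficients and every $\varepsilon>0$, eventually $\operatorname{spec}L(Y_n)\subset\operatorname{spec}L(y)+(-\varepsilon,\varepsilon)$.*

*In item 3, a countable dense set of coefficients suffices.*

**Fact E.4** ([BvH24, Theorem 2.6]). *Let $X=Z_0+\sum_iZ_i$ be an $N\times N$ matrix. Here $Z_0$ is deterministic and self-adjoint, and the $Z_i$ are independent, centered and self-adjoint with $\|Z_i\|\le R$. Let $G$ be Gaussian with the same mean and covariance as $X$. Set*
$$\sigma^2=\|\mathbb E(X-Z_0)^2\|,\qquad\sigma_*^2=\sup_{\|v\|_2=\|w\|_2=1}\mathbb E|v^*(X-Z_0)w|^2.$$
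*With probability at least $1-Ne^{-t}$, the Hausdorff distance between $\operatorname{spec}X$ and $\operatorname{spec}G$ is at most $C(\sigma_*t^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt)$, where $C$ is universal.*
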